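\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
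\newcommand{\ff}{\mathbf{f}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Lax}{Lax}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}

\begin{document}

\title{Finite-dimensional categorification of Reshetikhin--Turaev invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We categorify the Reshetikhin--Turaev link polynomials by finite-dimensional bigraded vector spaces, for every simple Lie algebra and all irreducible colours. In simply-laced type, including $E_8$, the homology of the unknot is the colouring representation with its principal grading. The homology comes from a functor-valued invariant of tangles, built from constructible kernels on moduli of framed quiver representations. A link determines an object in the horizontal trace of the category of kernels, and a purity theorem provides a finite-dimensional evaluation of that trace.
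\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{CKL}, Cautis, Kamnitzer and Licata lifted the R-matrix of two minuscule representations of $U_q(\mathfrak{sl}_m)$ to an equivalence of derived categories of coherent sheaves. Their aim, set out in \cite{CK}, was a geometric categorification of the Reshetikhin--Turaev tangle invariants. The restriction to minuscule weights is built into that approach. It makes the convolution varieties smooth, and this is what makes the resulting link homology finite dimensional.

The general question is the first of the two problems that close Khovanov's ICM address \cite{Kh1}: categorify the polynomial $P_L$ of a link $L$ coloured by arbitrary irreducible representations of an arbitrary simple Lie algebra $\g$. Webster \cite{We} constructed a homology for every $\g$ and all colours. It is finite dimensional for minuscule colours, but not in general. Already the unknot coloured by the adjoint representation of $\mathfrak{sl}_2$ has infinite-dimensional homology, and $P_L$ is recovered only after infinitely many cancellations. The same happens with categorified projectors \cite{CoK,Ca}. Finite-dimensional theories are known for some non-minuscule colours \cite{Kh2,RW,GW}. They rely on cabling a minuscule colour or on foams, and $E_8$ has no non-trivial minuscule representation and no known foam calculus.

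We prove the following.

\begin{Theorem}\label{thm:intro}
Let $\g$ be simple and simply laced. For each dominant weight $\la$ there are a monoidal category $\cK_\la$, a bimodule category $\cB_\la$ over Lusztig's Hall category, and an exact functor $\tau_\la$ from the horizontal trace $\Tr(\cK_\la)$ to finite-dimensional complexes of graded vector spaces, with the following properties.
\begin{enumerate}
\item The $\cB_\la$ have duals and braiding equivalences. These lift the R-matrix and generate a rigid braided category. Thus tangles act by functors, and an oriented link $L$ with colours $\la_1,\dots,\la_m$ determines an object $J(L)$ of $\Tr(\cK_{\la_1})\boxtimes\dots\boxtimes\Tr(\cK_{\la_m})$.
\item The cohomology $\HH(L)$ of $(\tau_{\la_1}\boxtimes\dots\boxtimes\tau_{\la_m})J(L)$, with an explicit shift, is a finite-dimensional bigraded link invariant with graded Euler characteristic $P_L$.
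\item The homology of the $\la$-coloured unknot is $V_\la$ with its principal grading. The homology of a split union is the tensor product of the homologies.
\end{enumerate}
\end{Theorem}

Diagram automorphisms act on the whole construction, and this covers the remaining types.

\begin{Theorem}\label{thm:intro2}
For every simple Lie algebra and every colouring by irreducible representations, $P_L$ is the graded Euler characteristic of a finite-dimensional bigraded link homology. In types $B$, $C$, $F$ and $G$ it is the sum of two eigenspaces of a diagram automorphism on the homology of Theorem \ref{thm:intro}, one of them shifted by $[1]$.
\end{Theorem}

We do not construct maps for link cobordisms. We expect $\HH$ to agree with Webster's homology for minuscule colours, but we do not prove this.

\subsection{Kernels on quiver moduli}

The usual categorification of $V_\la$ is the module category of a cyclotomic KLR algebra. For non-minuscule $\la$ this algebra has infinite global dimension, which is the source of the infinite complexes. We colour a strand instead by the monoidal category $\cK_\la$ generated by the kernels of the functors $\E_i$ and $\F_i$. These are constructible counterparts of the Hecke correspondences of \cite{CKL}. They act on Zheng's localization \cite{Zh} of the category of sheaves on framed quiver moduli; kernels of this kind were also studied by Li \cite{Li}.

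Two features of $\cK_\la$ matter. First, it is a full subcategory of sheaves, so the geometric maps that prove the Reidemeister moves are automatically defined over it. Second, it is generated by pure objects, so its Hom spaces are non-negatively graded. The second fact rests on a compactification of the diagonal.

\subsection{Tangles and traces}

The category $\cB_\la$ is a categorical Hopf bimodule, and its braiding lifts Woronowicz's formula \cite{Wo,Ro}. As in \cite{BLPW,We,FL}, a crossing compares the two orders in which two framings can be induced. The hard step is to invert a crossing between oppositely oriented strands. We reduce it to one calculation in the KLR algebra (Lemma \ref{lem:key}).

Closing a strand produces an object of $\Tr(\cK_\la)$. Positivity lets us truncate the usual Hochschild trace to its lowest degree, and this truncation is $\tau_\la$. The idea comes from \cite{BHLW}, where the trace of a cyclotomic KLR algebra is identified with a Weyl module for the current algebra, whose lowest graded piece is $V_\la$. We also borrow annular evaluation from \cite{QR}, and from \cite{GW,BHPW} the view that colours live in a horizontal trace. Folding is due to Lusztig \cite{Lu}, and has been applied to link homology in \cite{BER,Ag}.

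\subsection{Organization}

Section \ref{sec:setup} introduces the stacks and the kernels. Section \ref{sec:main} states their main properties (Theorem \ref{thm:main}) and derives the tangle invariant. Section \ref{sec:homology} deduces Theorems \ref{thm:intro} and \ref{thm:intro2}. Section \ref{sec:prelim} collects technical lemmas, and section \ref{sec:proofs} proves Theorem \ref{thm:main}. The last two sections do not use section \ref{sec:homology}.

\section{Geometric setup}\label{sec:setup}

\subsection{Notation}

Let $\kk=\overline{\mathbb Q}_\ell$ and let $\cV$ be the category of finite-dimensional complexes of $\mathbb Z$-graded $\kk$-vector spaces. We call the extra grading the \emph{weight}. The Tate twist $(-1)$ raises it by $2$, and we put $X\{n\}=X[2n](n)$. We write $\approx$ for an isomorphism up to shifts that depend only on dimension vectors.

A \emph{category} is a small, idempotent complete, stable $\cV$-linear $\infty$-category, so $\Hom$ is a graded complex. The tensor product over $\cV$ is $\boxtimes$. Subcategories are thick and stable under $\cV$, and quotients are idempotent completed. We write $\Ind\cC$ for the ind-completion. For module categories and lax linear functors see \cite[Chapter 1]{GR}.

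Let $Y$ be a quotient stack of finite type over $\mathbb F_q$. The graded derived category $D(Y)$ of Ho and Li \cite{HL} is obtained from the category of bounded mixed complexes by extension of scalars along the functor $D^b_m(\mathrm{Spec}\,\mathbb F_q)\to\cV$ which grades a Frobenius module by weights. Its Hom complexes are the geometric ones, graded by weight. If $Y$ has infinitely many components we take the direct sum over them. Kernels are composed by
\[
K\circ K'=\pi_{13!}(\pi_{12}^*K\otimes\pi_{23}^*K'),
\]
and $K^t$ is the transpose of $K$. Convolution takes place in the analogous categories $D^-$ of bounded above complexes \cite{LZ}, and has unit $\Delta_!\kk$.

We call a category \emph{positive} if it is generated by objects $P_a$, called \emph{basic}, such that $\Hom(P_a,P_b)$ has weights $\ge0$ and its weight zero part is $\delta_{ab}\kk$, in degree zero. For example $D(Y)$ is positive. Its basic objects are the simple perverse sheaves of weight zero, and a pure complex is a direct sum of shifts of them.

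\subsection{The stacks}

Let $Q$ be an orientation of the Dynkin diagram of the simply-laced algebra $\g$, with vertex set $I$. We identify a dimension vector $\nu$ with $\sum\nu_i\alpha_i$ and call $|\nu|=\sum\nu_i$ its \emph{height}.

Let $S$ be a finite set of strands, coloured by dominant weights $\la_s$. Enlarge $Q$ by a vertex for each $s\in S$, with $(\la_s,\alpha_i)$ arrows from $i$ to $s$. Let $\M_S$ be the stack of representations with the fixed line $\mathbb F_q$ at each new vertex. Its components are indexed by $\nu$, and each is the quotient of a vector space by $G_\nu=\prod_{i\in I}GL(\nu_i)$. For one strand of colour $\la$ we write $\M_\la$. If $a$ and $b$ are sheaves on the components $\nu$ of $\M_S$ and $\nu'$ of $\M_{S'}$, put
\[
\langle a,b\rangle=\sum_i\nu_i\nu'_i-\sum_{i\to k}\nu_i\nu'_k-\sum_{s\in S'}(\la_s,\nu).
\]

\subsection{The functors}

The stack of short exact sequences has a smooth map $p$ to $\M_S\times\M_{S'}$, which records the quotient and the subobject in this order, and a proper map $\pi$ to $\M_{S\sqcup S'}$. \emph{Induction} is $a*b=\pi_!p^*(a\boxtimes b)$. We allow $a$ and $b$ to depend on auxiliary parameter stacks. Induction is given by a kernel and is coherently associative. It makes $\cH=D(\M_\emptyset)$ a monoidal category, the \emph{Hall category}. Let $\cH_+$ be its part of positive height, let $\theta_i$ be the constant sheaf on the component $\alpha_i$, and put $\theta_\bi=\theta_{i_1}*\dots*\theta_{i_n}$ for a word $\bi$.

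\emph{Restriction} is the right adjoint $\Res=p_*\pi^!$ of induction. The left adjoint $\Res'\approx p_!\pi^*$ commutes with convolution in the parameter. We use the following standard facts.

\begin{enumerate}
\item[(H1)] The $\theta_\bi$ generate $\cH$ \cite{Lu}. Their Ext algebra is the KLR algebra, with $*$ given by juxtaposition of diagrams \cite{VV}. It has a basis of reduced permutation diagrams with dots \cite{KL}. Also $D(\M_\emptyset\times Y)=\cH\boxtimes D(Y)$, since each component of $\M_\emptyset$ has finitely many points and they have connected stabilizers.

\item[(H2)] Induction preserves purity. Up to shifts, it commutes with Verdier duality and with the Fourier transforms that reverse arrows \cite{Lu}.

\item[(H3)] (Braden's theorem \cite{Br,Ri}.) The left adjoint of $a\boxtimes b\mapsto a*b$ is, up to shift, the right adjoint of $a\boxtimes b\mapsto b*a$. This holds on all sheaves if $S$ or $S'$ is empty. In general it holds on the subcategory generated by sheaves that are equivariant for scaling the lines indexed by $S$. Every $a*b$ and $b*a$ is such a sheaf, since this scaling acts on $\M_S$ by inner automorphisms.

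\item[(H4)] (Mackey filtration.) Write $\Res a=a_1\boxtimes a_2$ and $\Res b=b_1\boxtimes b_2$ symbolically. Each component of $\Res(a*b)$ has a natural finite filtration, indexed by the dimension vectors of the four factors, with subquotients
\[
(a_1*b_1)\boxtimes(a_2*b_2)\,\{\langle a_2,b_1\rangle\}.
\]
The unit of adjunction is the inclusion of the term where $a_2$ and $b_1$ have dimension zero. The dual statement holds for $\Res'$.
\end{enumerate}

Fact (H4) is the sheaf form of Green's formula \cite{Gr}. For $\Res'$ one applies base change and stratifies the stack of pairs of subrepresentations by the dimension of their intersection. Since $\mathrm{Ext}^2=0$, each stratum is an affine bundle stack over the stack of the four outer exact sequences of the resulting $3\times3$ diagram. Verdier duality then gives the statement for $\Res$.

\subsection{The kernels}\label{se:kernels}

Fix $\la$ and let $\cD=D(\M_\la\times Y)$. Let $\sL$ be the right orthogonal of $\cH_+*\cD$ and let $\sR$ be the right orthogonal of $\cD*\cH_+$. By (H3), $\sL$ is also the left orthogonal of $\cD*\cH_+$, and $\sR$ is also the left orthogonal of $\cH_+*\cD$. We call the objects of the subcategory generated by $\cD*\cH_+$ \emph{right-induced}.

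Now take $Y=\M_\la$. By Lemma \ref{lem:decomp} there is a unique map $1_\nu\to\Delta_!\kk$ on the component $\nu$ such that $1_\nu\in\sL$ and the cone is right-induced. Put $\Pi=\bigoplus1_\nu$. Let $\I_i$ be the kernel of $\theta_i*-$, and define
\[
\F_i=\Pi\circ\I_i,\qquad \E_i=\I_i^t\circ\Pi .
\]
Proposition \ref{prop:grass} shows that these kernels are bounded and that almost all $1_\nu$ vanish. We define two subcategories of $D(\M_\la\times\M_\la)$:
\begin{itemize}
\item $\cK=\cK_\la$ is generated by all convolutions of the $1_\nu$, $\E_i$ and $\F_i$;
\item $\cB=\cB_\la$ is generated by $\cH*\cK*\cH$, with induction in the first variable.
\end{itemize}
Thus $\cB$ is an $\cH$-bimodule, with a commuting right action of $\cK$ by convolution. We put $\cA=\cK\boxtimes\cH$ and $\cC_\la=\cK1_0$, and we usually omit the sign $\circ$.

\section{Construction of the tangle invariant}\label{sec:main}

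\subsection{The target category}

Let $\cB^\vee=\Fun_\cA(\cB,\cA)$ be the category of right $\cA$-linear functors. It is an $(\cA,\cH)$-bimodule, with $(a\varphi h)(b)=a\,\varphi(h*b)$. For a sequence $\epsilon$ of coloured signs, let $\cB^\epsilon$ be the tensor product over $\cH$ of a factor $\cB_\la$ for each $+$ and a factor $\cB^\vee_\la$ for each $-$. It is a right module over $\cK^\epsilon$, the product of the corresponding categories $\cK_\la$, with reversed multiplication at the minus signs.

Let $\Sigma$ be an abstract oriented coloured one-dimensional cobordism from $\epsilon$ to $\epsilon'$. It defines a $(\cK^{\epsilon'},\cK^\epsilon)$-bimodule $\cK^\Sigma$, with a factor $\cK_\la$ for each arc and a factor
\[
\Tr(\cK_\la)=\cK_\la\otimes_{\cK_\la\boxtimes\cK_\la^{\mathrm{rev}}}\cK_\la
\]
for each circle. Gluing of cobordisms corresponds to relative tensor product.

Let $\cT$ be the following ordinary monoidal category. Its objects are the sequences $\epsilon$. A morphism $\epsilon\to\epsilon'$ is an isomorphism class of pairs $(\Sigma,f)$, where
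\[
f:\cB^\epsilon\to\cB^{\epsilon'}\otimes_{\cK^{\epsilon'}}\cK^\Sigma
\]
is $\cH$-bilinear and $\cK^\epsilon$-linear and preserves dimension vectors. The monoidal structure is $\otimes_\cH$, which we abbreviate to $\otimes$.

If $\cB$ is a dualizable right $\cA$-module, then
\[
\coev:\cH\to\cB\otimes_\cA\cB^\vee,\qquad \ev:\cB^\vee\otimes\cB\to\cA
\]
are morphisms of $\cT$, over a cup and a cap, and they satisfy the zigzag identities. A morphism $f:\cB_\la\otimes\cB_\mu\to\cB_\mu\otimes\cB_\la$ over the transposition then has a \emph{mate}
\[
m(f):\cB_\mu^\vee\otimes\cB_\la\to\cB_\la\otimes\cB_\mu^\vee,\qquad m(f)(\varphi\otimes b)(x)=(\varphi\otimes1)f(b\otimes x).
\]

\subsection{The Main Theorem}

\begin{Theorem}\label{thm:main}
Let $\la$ and $\mu$ be dominant weights.
\begin{enumerate}
\item $\cK_\la$ is a rigid monoidal category. It is positive, with finitely many basic objects. It is generated by the kernels $\F_\bi\E_\bj1_\nu$, and these are direct sums of shifts of basic objects. The basic objects of $\cC_\la$ are images of those of $\cH$ under $h\mapsto\Pi(h*1_0)$.
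\item $\cB_\la$ is stable under restriction, $\cB_\la\cap\sL=\cK_\la$, and $\cB_\la$ is a dualizable right $\cA$-module.
\item There are isomorphisms $\sigma:\cB_\la\otimes\cB_\mu\to\cB_\mu\otimes\cB_\la$ in $\cT$, over the transposition, which satisfy the Yang--Baxter equation and
\begin{equation}\label{eq:sigma}
\sigma(l\otimes r)\cong r\otimes l\,\{\langle l,r\rangle\}\qquad(l\in\sL,\ r\in\sR).
\end{equation}
\item The mates $m(\sigma)$ and $m(\sigma^{-1})$ are equivalences.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor:tangle}
The morphisms $\sigma^{\pm1}$, $\ev$, $\coev$ and $m(\sigma^{\pm1})^{-1}$ generate a rigid braided monoidal subcategory of $\cT$.
\end{Corollary}

\begin{proof}
Put $c_{+,+}=\sigma$, $c_{+,-}=m(\sigma)^{-1}$ and $c_{-,+}=m(\sigma^{-1})$, and let $c_{-,-}$ be the transpose of $\sigma$. Extend $c$ to sequences by the hexagon axioms. The maps $c_{+,\epsilon}$ and $c_{\epsilon,+}$ are natural in $\epsilon$. Indeed, naturality for $\sigma$ is the Yang--Baxter equation, naturality for $\ev$ and $\coev$ is the definition of the mates, and naturality passes to inverses. The maps $c_{-,\epsilon}$ and $c_{\epsilon,-}$ are obtained from these by taking mates and inverses, so they are natural too. Finally, a one-sided dual in a braided category is two-sided.
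\end{proof}

We regard $\sigma$ as the positive crossing. In a rigid braided category, a tangle diagram whose closed components have rotation number zero defines a morphism that depends only on its regular isotopy class \cite{FY,Se}. Every oriented link has a diagram in which each component has rotation number $0$ and writhe $-1$, and this diagram is unique up to regular isotopy \cite{Tra,FY}. So a coloured link $L$ gives a functor $\cH\to\cH\boxtimes\Tr(\cK_{\la_1})\boxtimes\dots\boxtimes\Tr(\cK_{\la_m})$. Its value on the unit has dimension vector zero. This value is the link invariant
\[
J(L)\in\Tr(\cK_{\la_1})\boxtimes\dots\boxtimes\Tr(\cK_{\la_m}).
\]
By construction $J$ takes split unions to external products.

\section{The link homology}\label{sec:homology}

\subsection{Construction of the trace}

From now on $\sL$ and $\sR$ denote their intersections with the bimodule under discussion. Lemma \ref{lem:decomp}(a) gives right $\cK$-linear equivalences
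\[
\cK=\sL\simeq\cB/\cB\cH_+\simeq\sR\simeq\cB/\cH_+\cB\simeq\sL=\cK .
\]
Their composite is left convolution with an invertible object $w'=\bigoplus w'_\nu$.

On $\cB/\cB\cH_+$ the kernel $\F_i$ acts as $\theta_i*-$. By Lemma \ref{lem:decomp}(b), the equivalence through $\sR$ takes $\theta_i*x$ to $x*\theta_i[1]\{\langle\theta_i,x\rangle\}$, and the equivalence through $\sL$ takes $x*\theta_i$ to $\theta_i*x[1]\{\langle x,\theta_i\rangle\}$. Hence
\begin{equation}\label{eq:wF}
w'\F_i1_\nu\cong\F_iw'1_\nu[2]\{(\nu-\la,\alpha_i)\}.
\end{equation}
Put $d(\nu)=\frac12(\nu,\nu)-(\la,\nu)$ and
\[
w_\nu=w'_\nu[-2|\nu|]\{|\nu|-d(\nu)\}.
\]
Then $w_0=1_0$ and $w\F_i\cong\F_iw$. Taking adjoints gives $w\E_i\cong\E_iw$. Let $\tr:\cK\to\Tr(\cK)$ be the canonical functor.

\begin{Lemma}\label{lem:trace}
The objects $\tr(w_\nu)$ generate $\Tr(\cK)$, and the algebra $\End(\tr w)$ has weights $\ge0$.
\end{Lemma}

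\begin{proof}
The functor $\tr$ kills $1_\nu\cK1_{\nu'}$ for $\nu\ne\nu'$. The category $1_\nu\cK1_\nu$ is generated by $w_\nu$ and the objects $w_\nu\F_\bi\E_\bj$ with $\bj$ non-empty. Such an object has the same trace as $\E_\bj w_\nu\F_\bi$, which lives over a smaller dimension vector. The first claim follows by induction.

Since $\cK$ is rigid, $\End(\tr w)$ is the Hochschild complex of $\cK$ twisted by $\phi(u)=wuw^{-1}$; see \cite[\S3.8]{GKRV} and \cite{GHW}. It can be computed on basic objects, where its terms are
\[
\Hom(P_0,P_1)\otimes\dots\otimes\Hom(P_k,\phi P_0).
\]
The functor $\phi$ fixes each $\F_\bi\E_\bj1_\nu$, so it permutes the indecomposable summands of each. Hence some power $\phi^N$ fixes all basic objects. Suppose that the term above has a non-zero class of weight $e$. Multiplying it with its images under $\phi,\dots,\phi^{N-1}$ gives a non-zero class of weight $Ne$ in a tensor product of Homs around a closed cycle of shifted basic objects. The shifts cancel around the cycle, so $Ne\ge0$.
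\end{proof}

The action of $\cK$ on $\cC_\la$ gives a functor
\[
T:\Tr(\cK)\to\Ind\cV,\qquad T(\tr u)=HH(\cC_\la,u).
\]
By Lemma \ref{lem:trace}, such a functor is the same as a module over $\End(\tr w)$. Here the module is $HH(\cC_\la,w)$.

The functor $w$ fixes the objects $\F_\bi1_0$, and their classes span the Grothendieck group of $\cC_\la$ over the fraction field of $K_0(\cV)$. It also permutes their summands. So it sends each basic object $P$ to a shift of $P$, and the shift is trivial because the permutation has finite order. Therefore $HH(\cC_\la,w)$ has weights $\ge0$, and its weight zero part is the finite-dimensional space $\bigoplus_P\Hom(P,wP)_0$. By Lemma \ref{lem:trace}, the part of positive weight is a submodule. We define
\[
\tau_\la:\Tr(\cK_\la)\to\cV
\]
to be the functor given by the quotient module. It takes values in $\cV$ because it does so on generators. Explicitly,
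\begin{equation}\label{eq:tau}
\tau_\la(\tr w_\nu)=\bigoplus_{P\in1_\nu\cC_\la\text{ basic}}\Hom(P,wP)_0 ,
\end{equation}
a sum of lines in bidegree $(0,0)$. The number of lines is $\dim V_\la(\la-\nu)$, by \cite{Zh} or by the proof of Theorem \ref{thm:euler} below.

For a link with linking numbers $\mathrm{lk}_{st}$ put
\[
N(L)=\sum_s(\la_s,2\rho)+2\sum_{s<t}\mathrm{lk}_{st}(\la_s,\la_t)\in\mathbb Q .
\]
We define $\HH(L)$ to be the cohomology of $(\tau_{\la_1}\boxtimes\dots\boxtimes\tau_{\la_m})J(L)$, with all weights lowered by $N(L)$. It is a finite-dimensional link invariant, and it is multiplicative under split union.

\begin{Proposition}\label{prop:unknot}
The homology of the $\la$-coloured unknot is $V_\la$, placed in cohomological degree zero, with $V_\la(\mu)$ in weight $-(\mu,2\rho)$.
\end{Proposition}

\begin{proof}
The diagram is a figure eight, so $J$ is the image of $\coev(1)$ under $c=\ev\circ\, m(\sigma)^{-1}$. We use the notation of Proposition \ref{prop:dual}, refined by dimension vectors. The object $\coev(1)$ is an iterated extension of the $r_\nu\otimes q_\nu$.

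The functor $c$ is $\cH$-bilinear and preserves dimension vectors, so it kills objects of negative height. Hence $c(b\otimes q_\nu)=0$ for every $b\in\cH_+\cB$ of dimension vector $\nu$. We may therefore replace $r_\nu$ by $w'_\nu\in\sL$. By (\ref{eq:sigma}) we have $m(\sigma)(q_\nu\otimes w'_\nu)\cong w'_\nu\otimes q_\nu\{d(\nu)\}$. So $J$ is an iterated extension of the objects
\[
\tr(w'_\nu)\{-d(\nu)\}=\tr(w_\nu)(-|\nu|).
\]
By (\ref{eq:tau}), $\tau_\la$ sends all of them to cohomological degree zero, and the claim follows.
\end{proof}

\subsection{The map on the Grothendieck group}

We treat all types together. Let $\gamma$ be an automorphism of $Q$ of order $1$, $2$ or $3$ such that no arrow joins two vertices of one orbit. The sums $\alpha_o=\sum_{i\in o}\alpha_i$ over the orbits $o$ are the simple roots of a simple Lie algebra $\g_\gamma$, whose dominant weights are the $\gamma$-invariant dominant weights of $\g$. Every simple Lie algebra arises in this way \cite[14.1]{Lu}. For Theorem \ref{thm:intro} one takes $\gamma=1$.

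Suppose that all colours are invariant. Then $\Gamma=\langle\gamma\rangle$ acts on our stacks. The functors $\sigma$, $\ev$, $\coev$ and $\tau_\la$ are equivariant, and so are the Yang--Baxter and zigzag isomorphisms, since their constructions involve no choices. So $\HH(L)$ is a link invariant as a representation of $\Gamma$. For an equivariant graded complex $X$ put
\[
\chi(X)=\sum_{i,j}(-1)^iv^{-j}\,\mathrm{trace}\big(\gamma,H^{i}(X)_{\text{weight }j}\big).
\]
Let $P_L$ be the Reshetikhin--Turaev invariant of the zero-framed link for $U_v(\g_\gamma)$. Our convention is that a positive crossing multiplies a product of highest weight vectors by $v^{(\la,\mu)}$, and that the unknot has value $\sum_\mu\dim V_\la(\mu)v^{(\mu,2\rho)}$.

\begin{Theorem}\label{thm:euler}
We have $\chi(\HH(L))=P_L$.
\end{Theorem}

\begin{proof}
For a category $\cC$ with an action of $\Gamma$, let $K(\cC)$ be the Grothendieck group of equivariant objects, with scalars extended along $\chi$ to the field generated over $\kk$ by the rational powers of $v$. A positive category has a semiorthogonal decomposition into semisimple pieces, indexed by the shift of weight. So its group $K$ has a basis indexed by the $\gamma$-fixed basic objects, and $K$ commutes with $\boxtimes$ on positive categories. By Proposition \ref{prop:dual}, $K$ then commutes with the tensor products and duals that define $\cB^\epsilon$.

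\smallskip
\noindent{\bf Step 1.} Twist all products by $x\cdot y=v^{-\langle x,y\rangle}x*y$. This is a monoidal autoequivalence of graded vector spaces, so it does not change link invariants. Give the components $\nu$ of $K(\cH)$ and $K(\cB_\la)$ the degrees $-\nu$ and $\la-\nu$. By \cite[13.2]{Lu}, $K(\cH)$ becomes $\ff=U_v^-(\g_\gamma)$. This is a Hopf algebra in graded vector spaces with braiding $v^{(\mu,\mu')}$.

We recall the following from \cite{Wo,BD,Ma}. Hopf bimodules over $\ff$ form a braided category under $\otimes_\ff$. The braiding is the unique bimodule map with $l\otimes r\mapsto v^{(\mu,\mu')}r\otimes l$ for $l$ left coinvariant of degree $\mu$ and $r$ right coinvariant of degree $\mu'$. Taking left coinvariants is a braided equivalence with Yetter--Drinfeld modules. The finite-dimensional Yetter--Drinfeld modules are the finite-dimensional $U_v(\g_\gamma)$-modules, with their usual braiding.

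By (H4), $K(\cB)$ is a Hopf bimodule. It equals $\ff\otimes K(\cK)$, and its left coinvariants are $K(\cK)$. The class of $\{1\}$ is $v^2$, and
\[
\langle l,r\rangle+\langle r,l\rangle=(\la-\nu,\mu-\nu')-(\la,\mu)
\]
for $l\in\cB_\la$ and $r\in\cB_\mu$ of dimension vectors $\nu$ and $\nu'$. So (\ref{eq:sigma}) shows that $\sigma$ induces $v^{-(\la,\mu)}$ times the braiding. This is the sense in which $\sigma$ lifts the R-matrix.

\smallskip
\noindent{\bf Step 2.} The action of $U_v(\g_\gamma)$ on $K(\cK)$ commutes with right multiplication. It is therefore left multiplication through a semisimple subalgebra $\mathbf S$, which contains the classes of the $1_\nu$. The submodule $K(\cC_\la)$ is generated by the highest weight vector $[1_0]$, by Theorem \ref{thm:main}(1). So it is $V_\la$.

The Hopf bimodule $K(\cB)$ is obtained from $\ff\,\mathbf S$ by extending scalars from $\mathbf S$ to $K(\cK)$, and so are its braiding and its dual. Hence $[J(L)]$ is the image of an element $j$ in the tensor product of the spaces $\mathbf S/[\mathbf S,\mathbf S]$. Evaluating $j$ on the characters of the $V_{\la_s}$ amounts to colouring by the Hopf bimodules $\ff\,\mathbf S\otimes_{\mathbf S}V_{\la_s}$. The result is $P_L$ times a factor $v^{-(\la_s,\la_s+2\rho)}$ for the framing of each component, and a factor $v^{\mp(\la_s,\la_t)}$ for each crossing of sign $\pm$. These factors multiply to $v^{-N(L)}$.

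\smallskip
\noindent{\bf Step 3.} It remains to see that the trace $\chi\circ\tau_\la\circ\tr$ on $\mathbf S$ is the character of $V_\la$. The class $[w]$ lies in $\mathbf S$, since the projections that define it make sense in the Hopf bimodule $\ff\,\mathbf S$. The computation (\ref{eq:wF}) applies in $K(\cB)$ to each primitive generator $\theta_o$ of $\ff$, and shows that $[w]$ commutes with the lowering operators. So $[w]$ is central in $\mathbf S$. It is invertible, and it acts on $V_\la$ by $1$ because $w_0=1_0$.

By (\ref{eq:tau}), the trace $u\mapsto\chi(\tau_\la\tr(wu))$ sends $1_\nu$ to the trace of $[w]$ on $K(1_\nu\cC_\la)$, which is $\dim V_\la(\la-\nu)$. Formal characters are linearly independent, so this trace is the character of $V_\la$. Replacing $u$ by $[w]^{-1}u$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:intro} and \ref{thm:intro2}]
The first theorem combines Corollary \ref{cor:tangle}, Proposition \ref{prop:unknot} and Theorem \ref{thm:euler} with $\gamma=1$. For the second, let $\zeta$ be a primitive root of unity of the same order as $\gamma\neq1$, and write $\HH(L)_z$ for the $z$-eigenspace of $\gamma$. If the order is $3$, then $\HH(L)_\zeta$ and $\HH(L)_{\zeta^2}$ have the same Euler characteristic, because $P_L$ has rational coefficients. For either order it follows that $\HH(L)_1\oplus\HH(L)_\zeta[1]$ has Euler characteristic $P_L$.
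\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Semiorthogonal decompositions}

Let $\cD\subset D(\M_\la\times Y)$ be a sub-bimodule that is stable under restriction. This means that restriction maps it to $\cH\boxtimes\cD$ and to $\cD\boxtimes\cH$. A subscript $n$ denotes the part of height $n$. Let $\cD^{\ge n}$ be the right orthogonal of $\cH*\cD_{<n}$. By (H3) it is also the left orthogonal of $\cD_{<n}*\cH$.

\begin{Lemma}\label{lem:decomp}
\begin{enumerate}
\item[(a)] The category $\cD^{\ge n}$ is generated by $\cH*\sL_{\ge n}$, and also by $\sL_{\ge n}*\cH$. In particular it is a sub-bimodule. Likewise $\cD$ is generated by $\cH*\sR$, and also by $\sR*\cH$. Each of $\sL$ and $\sR$ maps by an equivalence to each of $\cD/\cH_+\cD$ and $\cD/\cD\cH_+$.
\item[(b)] For $l\in\sL_n$ and $h\in\cH$ there is a natural map $h*l\{\langle l,h\rangle\}\to l*h$ with cone in $\cD^{>n}$. For $h=\theta_i$ the cone is in $\sL$. Likewise, for $r\in\sR$ there is a natural map $r*\theta_i\{\langle\theta_i,r\rangle\}\to\theta_i*r$ with cone in $\sR$.
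\item[(c)] Let $l\in\sL$ and $r\in\sR$, and let $x,y$ be sheaves on $\M_S\times Y'$ for any set $S$ of further strands. Induction gives isomorphisms
\begin{align*}
\Hom(l,r)\otimes\Hom(x,y)&\cong\Hom(l*x,r*y),\\
\Hom(x,y)\otimes\Hom(r,l)&\cong\Hom(x*r,y*l).
\end{align*}
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We use induction on the height of $b\in\cD^{\ge n}$, and then descending induction on $n$. If $b$ has height $\le n$ then $b\in\sL_n$. Otherwise let $t\in\cH_+\boxtimes\cD_n$ be the corresponding component of $\Res b$. By associativity, $t$ is right orthogonal to $\cH\boxtimes\cH_+\cD$. By the inductive hypothesis, $\sL_n$ and $(\cH_+\cD)_n$ form a semiorthogonal decomposition of $\cD_n$. So $t\in\cH\boxtimes\sL_n$. Let $b'$ be induced from $t$. By (H4), $b'\in\cD^{\ge n}$ and the unit identifies $t$ with the same component of $\Res b'$. So the cone of the counit $b'\to b$ lies in $\cD^{>n}$. This proves the first assertion.

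The other three generation statements follow in the same way, using $\Res'$ or the other side. They give four semiorthogonal decompositions, and hence the four equivalences.

(b) By (H4), the restriction of $l*h$ to $\cH\boxtimes\cD$ is
\begin{equation}\label{eq:reslh}
h_1\boxtimes(l*h_2)\{\langle l,h_1\rangle\}.
\end{equation}
So the required map is the counit in (a), for $b=l*h$. An object of $\cD^{>n}$ of height $n+1$ is in $\sL$. The statement for $r$ is the mirror image.

(c) Consider the terms of (H4) for $\Res(r*y)$. Since $r\in\sR$, the factor $r_2$ has dimension zero. Since $l$ is left orthogonal to $\cD\cH_+$, a term receives no maps from $l\boxtimes x$ unless $y_1$ has dimension zero. Only the unit term remains. The second formula is the mirror image.
\end{proof}

\subsection{Grassmannian descriptions}

The category $\sL$ is the kernel of components of $\Res'$. So it makes sense in $D^-$, where it is stable under right convolution and left orthogonal to all right-induced complexes.

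\begin{Lemma}\label{lem:unit}
The kernels in $D^-(\M_\la\times\M_\la)$ that lie in $\sL$ in both variables form a monoidal category with unit $\Pi$, and $\Pi^t\cong\Pi$.
\end{Lemma}

\begin{proof}
For any $K$, the complex $\Pi K$ is in $\sL$ and the cone of $\Pi K\to K$ is right-induced. Hence $\Pi K\cong K$ if $K\in\sL$, and $\Pi K=0$ if $K$ is right-induced. A kernel is in $\sL$ in its second variable exactly when its convolution with the kernel of $\cD\boxtimes\cH_+\to\cD$ vanishes. So $\Pi$ has this property, and $K\Pi\cong K$ for every $K$ with this property. Thus $\Pi$ is a unit. Transposition reverses convolution, so $\Pi^t$ is a unit as well.
\end{proof}

Since $\theta_i*-$ preserves right-induced objects, we have $\F_i\cong\Pi\I_i\Pi$ and $\E_i\cong\F_i^t$. So both kernels belong to this monoidal category.

\begin{Proposition}\label{prop:grass}
\begin{enumerate}
\item[(a)] The kernels $\E_i$ and $\F_i$ preserve bounded objects of $\sL$, and each is left and right dual to the other up to shift.
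\item[(b)] The kernel $\E_j\F_i1_\nu$ lies in the subcategory generated by $\F_i\E_j1_\nu$ and $1_\nu$.
\item[(c)] Only finitely many $1_\nu$ are non-zero.
\end{enumerate}
\end{Proposition}

\begin{proof}
We follow \cite{Zh}. By (H2) we may reverse arrows so that $i$ is a source. Let $\widetilde V_i$ be the sum of the spaces at the heads of the arrows from $i$. Let $\M^i$ be the open substack where $V_i\to\widetilde V_i$ is injective. Its components are Grassmannian bundles over the stack of representations with the vertex $i$ deleted.

The simple representation at $i$ is injective. So, for extensions having it as the subobject, $p$ is a unipotent gerbe and $\pi$ maps onto the complement of $\M^i$. Hence the left orthogonal of the objects $b*\theta_i$ consists of the extensions by zero from $\M^i$. It contains $\sL$.

Restricted to $\M^i$, the functor $\theta_i*-$ is given by the correspondence $\{V_i\subset V_i'\subset\widetilde V_i\}$ with $\dim V_i'/V_i=1$. By Lemma \ref{lem:decomp}(b) this correspondence preserves $\sL$, and acts there as $\F_i$. The kernel $\I_i^t$ is left adjoint to $\I_i$ up to shift, and preserves extensions by zero from $\M^i$. So $\E_i$ is given, up to shift, by the transposed correspondence. The correspondence is smooth and proper over both factors, which proves (a).

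Put $N=(\la-\nu,\alpha_i)=\dim\widetilde V_i-2\nu_i$. The decomposition theorem gives the usual $\mathfrak{sl}_2$ relations between these kernels on Grassmannian bundles \cite{Zh}. If $N\ge0$, then up to shifts $\E_i\F_i1_\nu$ is the sum of $\F_i\E_i1_\nu$ and $N$ copies of $1_\nu$, and $1_\nu$ is a summand of $\E_i^N\F_i^N1_\nu$. If $N\le0$ the roles of $\E_i$ and $\F_i$ are exchanged. This gives (b) for $i=j$. It also shows that $\{\la-\nu:1_\nu\ne0\}$ is invariant under the Weyl group. This set is bounded above by $\la$, so it is finite.

Finally let $i\ne j$ and $l\in\sL$. Up to shift, $\F_il$ is the cone of $\theta_i*l\to l*\theta_i$. By (H4), $\I_j^t$ commutes up to shift with $\theta_i*-$ and with $-*\theta_i$. Applying $\Pi\I_j^t$ to this cone gives $\E_j\F_il\approx\F_i\E_jl$.
\end{proof}

\subsection{A calculation in the KLR algebra}

A lax $\cH$-linear functor $G$ between ind-completed right modules has coherent maps $G(x)*h\to G(x*h)$. All our lax functors preserve colimits, and $\Lax(G,G')$ denotes the complex of maps between two of them. The linear functors form a full subcategory. The right adjoint of a linear functor is lax linear, and the adjunction is compatible with the lax structures. Let $\partial_h$ be the right adjoint of $h*-$.

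\begin{Lemma}\label{lem:key}
Let $\cC$ be a category, let $c\in\cC$, and let $G:\Ind\cH\to\Ind(\cC\boxtimes\cH)$ be lax $\cH$-linear. Then the dot $x$ on $\theta_i$ acts invertibly on $\Lax\big(G(\theta_i*-),\,c\boxtimes-\big)$.
\end{Lemma}

\begin{proof}
We omit shifts. By adjunction,
\begin{equation}\label{eq:free}
\Lax(y*\partial_h(-),G')=\Hom(y,G'(h)).
\end{equation}
So the functors $y*\partial_h$ generate all lax functors under colimits, where $h=\theta_{\bj}$ and $y=c'\boxtimes\theta_{\bj'}$. We may assume that $G$ is one of them. Then $\cC$ contributes only a tensor factor $\Hom(c',c)$, which we suppress.

Let $k$ run over the positions of the letter $i$ in $h$, and let $h_k$ be $h$ with that letter removed. Consider the following diagrams:
\begin{itemize}
\item $g_k:h\to\theta_i*h_k$ moves the $k$th strand to the front;
\item $e_k:h_k*\theta_i\to h$ moves the last strand to position $k$;
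\item $g:h*\theta_i\to\theta_i*h$ moves the last strand to the front.
\end{itemize}
By (\ref{eq:free}), $g$ and the diagrams $x^ng_k$ define a map of lax functors
\[
(\theta_i*\partial_h)\ \oplus\ \bigoplus_{k,\,n\ge0}\partial_{h_k}\longrightarrow\partial_h(\theta_i*-).
\]
This is an isomorphism. To see it, evaluate on $\theta_{\mathbf a}$ and take maps from $\theta_{\mathbf b}$. The right side becomes $\Hom(h*\theta_{\mathbf b},\theta_i*\theta_{\mathbf a})$. The summands on the left account for its basis diagrams, according to whether the strand ending at the front starts in $\theta_{\mathbf b}$ or at position $k$ of $h$.

So a class in $\Lax(y*\partial_h(\theta_i*-),\mathrm{id})$ is a family of classes
\[
a\in\Hom(y*\theta_i,h),\qquad b_{k,n}\in\Hom(y,h_k)\quad(n\ge0).
\]
Sliding the dot through the crossings of $g$ gives
\[
xg=g(1*x)+\sum_k\pm(1*e_k)(g_k*1).
\]
Therefore $x$ acts by
\[
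(a,\ b_{k,n})\longmapsto\Big(a(1*x)+\sum_k\pm e_k(b_{k,0}*1),\ \ b_{k,n+1}\Big).
\]
The basis theorem also gives
\[
\Hom(y*\theta_i,h)=\bigoplus_{k,\,n\ge0}e_k\big(\Hom(y,h_k)*x^n\big),
\]
and so this map is bijective.
\end{proof}

\section{Properties of the kernels}\label{sec:proofs}

\subsection{Adjunctions}

By Proposition \ref{prop:grass}, $\cK$ is a rigid monoidal category of bounded kernels, and it is generated by the finitely many non-zero $\F_\bi\E_\bj1_\nu$.

\begin{Lemma}\label{lem:closed}
The bimodule $\cB$ is stable under restriction, and $\cB\cap\sL=\cK$.
\end{Lemma}

\begin{proof}
Let $\cD=D(\M_\la\times\M_\la)$. By Lemma \ref{lem:decomp}(b), $-*\theta_i$ acts on $\cD/\cH_+\cD\simeq\sL$ as a shift of $\F_i$. So the projection to $\sL$ maps $\cB$ to $\cK$, which is the second claim.

It also follows that the right adjoint of $-*\theta_i$ acts on $\sL$ as a shift of $\E_i$. So for $u\in\cK$, the contraction of $\Res u\in\cD\boxtimes\cH$ with each $\Hom(\theta_\bi,-)$ lies in $\cK$. Hence $\Res u$ lies in $\Ind(\cK\boxtimes\cH)$. Being compact, it lies in $\cK\boxtimes\cH$. The restriction of $u$ on the other side is trivial, and (H4) gives the first claim.
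\end{proof}

Let $l_n=1_n=\bigoplus_{|\nu|=n}1_\nu$, and let $r_n\in\sR$ be the object with the same image in $\cB/\cB\cH_+$. Define $\cA$-linear functors $j_n,i_n:1_n\cA\to\cB$ by $j_n(a)=l_na$ and $i_n(a)=r_na$.

\begin{Proposition}\label{prop:dual}
\begin{enumerate}
\item[(a)] There are $\cA$-linear adjunctions $j_n\dashv q_n$ and $p_n\dashv i_n$. The functors $q_ni_k$ and $p_nj_k$ are the identity for $k=n$ and zero otherwise. The functors $q_nj_k$ and $p_ni_k$ are the identity for $k=n$ and zero for $k<n$.
\item[(b)] The identity of $\cB$ is an iterated extension of the $j_np_n$, and also of the $i_nq_n$.
\item[(c)] $\cB$ is a dualizable right $\cA$-module.
\end{enumerate}
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:decomp}(c), $\Hom(j_na,i_ka')=\delta_{nk}\Hom(a,a')$. The images of the $i_k$ generate $\cB$. So $j_n$ has a right adjoint $q_n$, and its lax structure is invertible because it is so on these images. The same argument gives $p_n$. The cone of $l_n\to r_n$ lies in the subcategory generated by $\cB_{<n}*\cH$. That subcategory is generated by the images of the $j_k$ with $k<n$, and also by those of the $i_k$ with $k<n$. This gives the rest of (a).

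By (a), the images of the $j_n$ form a finite semiorthogonal decomposition of $\cB$ by $\cA$-submodules, with projections $j_np_n$. The same holds for the $i_n$, with projections $i_nq_n$. This is (b).

For (c), let $\cN$ be any right $\cA$-module. By (b), both $\cN\otimes_\cA\cB^\vee$ and $\Fun_\cA(\cB,\cN)$ are generated by the objects $y\otimes q_n$, and also by the objects $y'\otimes p_k$. The adjunctions in (a) show that $\Hom(y\otimes q_n,y'\otimes p_k)=\delta_{nk}\Hom(y1_n,y'1_n)$ in both categories. So the canonical functor between them is an equivalence.
\end{proof}

The second formula of Lemma \ref{lem:decomp}(c) gives the mirror image of (a). In particular $\cH\boxtimes\sR_n\to\cB$ has a left $\cH$-linear right adjoint. Moreover $\cB^{\ge n}/\cB^{>n}$ is free on $\sL_n$, both as a left and as a right $\cH$-module.

\subsection{Purity}

\begin{Proposition}\label{prop:pure}
Part (1) of Theorem \ref{thm:main} holds.
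\end{Proposition}

\begin{proof}
Let $\cD=D(\M_\la\times\M_\la)$, and let $\cN$ be generated by the objects that are right-induced in either variable. Since $\cK$ is left orthogonal to $\cN$, it embeds in $\cD/\cN$.

\smallskip
\noindent{\bf Step 1.} The category $\cD/\cN$ is positive. Indeed, by (H2), $\cN$ is generated by a set of basic objects of $\cD$. Let $P,P'$ be basic objects outside this set. Their Hom in the quotient is the cone of a map to $\Hom(P,P')$ from the bar complex with terms $\Hom(P,N_0)\otimes\dots\otimes\Hom(N_k,P')$, where the $N_s$ are in the set. All these terms have positive weights.

\smallskip
\noindent{\bf Step 2.} We show that $\Delta_!\kk$ is isomorphic in $\cD/\cN$ to a pure complex. Write a component of $\M_\la$ as $E/G$, where $G=G_\nu$ acts on the graded vector space $V$. Embed $G$ in the product of the variety of complete collineations of $V\oplus\mathbb F_q$ and a Grassmannian of $E\oplus E$, by sending $g$ to $g\oplus1$ and to the graph of $g$. Let $\overline G$ be the closure and let $Z\to\overline G$ be the tautological vector bundle. The map $f:Z\to E\times E$ is proper and $G\times G$-equivariant. Over the open set $G$, the induced map of quotient stacks is $\Delta$. Let $\mathcal I$ be the pullback to $Z$ of the intersection complex of $\overline G$, normalized to be $\kk$ on $G$. Then $f_!\mathcal I$ is pure, and it suffices to show that each boundary orbit of $\overline G$ contributes an object of $\cN$.

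By the Cartan decomposition, every boundary orbit contains a point $z=\lim_{t\to0}\xi(t)$ for a cocharacter $\xi\ne0$ of the diagonal torus. There are finitely many such points. Let $P_\pm=MU_\pm$ be the opposite parabolic subgroups defined by $\xi$. The stabilizer of $z$ contains $U_+\times U_-$. It is contained in $P_+\times P_-$, because a complete collineation determines a pair of flags. Grading $E$ by $\xi$, the fibre of $Z$ over $z$ is
\[
\{(x,x')\in E_{\ge0}\times E_{\le0}:x_0=x'_0\}.
\]
On this orbit $\mathcal I$ is pulled back from the classifying stack of the stabilizer, and hence from that of its quotient by $U_+\times U_-$. So the contribution of the orbit is induced from a complex on $(E_0/M)^2$, through $P_+$ in the first variable and through $P_-$ in the second. The framing line has degree zero. If $V_{>0}\ne0$, it is an unframed subrepresentation of $x$, and the contribution is right-induced in the first variable. Otherwise $V_{<0}\ne0$, and the contribution is right-induced in the second.

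\smallskip
\noindent{\bf Step 3.} We have $\F_\bi\E_\bj\cong\Pi\,\I_\bi\I_\bj^t\,\Pi$, where $\I_\bi$ and $\I_\bj^t$ denote the corresponding products. By Lemma \ref{lem:unit} this is isomorphic in $\cD/\cN$ to $\I_\bi\I_\bj^t$. The latter is obtained from $\Delta_!\kk$ by applying functors $\theta_i*-$ in the two variables. These functors preserve $\cN$ and purity. So each $\F_\bi\E_\bj1_\nu$ is a sum of shifts of basic objects of $\cD/\cN$, and $\cK$ is generated by these finitely many summands.

Finally, $\cC_\la$ is generated by the images of the objects $h*1_0$. The framing vertex is a sink, so $h*1_0$ is the pullback of $h$ along the vector bundle $\M_\la\to\M_\emptyset$. It is simple when $h$ is, and the last assertion follows.
\end{proof}

\subsection{The braid relation}

For strands $1,\dots,n$ with bimodules $\cB_1,\dots,\cB_n$, induction gives a functor
\[
\cB_1\otimes\dots\otimes\cB_n\to D\big(\M_{\{1,\dots,n\}}\times\M_{\la_1}\times\dots\times\M_{\la_n}\big),
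\]
which is $\cH$-bilinear and linear over each $\cK_{\la_s}$. It is fully faithful. Indeed, its source is generated by objects $l\otimes x$ and also by objects $r\otimes y$. By Proposition \ref{prop:dual}(a), $\Hom(l\otimes x,r\otimes y)=\Hom(l,r)\otimes\Hom(x,y)$, so the claim follows from Lemma \ref{lem:decomp}(c) by induction on $n$. We denote the image by $\cO_{1\dots n}$, and similarly for other orders of the strands.

\begin{Proposition}\label{prop:braid}
Part (3) of Theorem \ref{thm:main} holds.
\end{Proposition}

\begin{proof}
Let $\cD_{12}$ be generated by $\cO_{12}$ and $\cO_{21}$. Write $\Res_{21}$ and $\Res'_{12}$ for the restrictions that separate the strands in the indicated order. By (H3) they have the same kernel $\cN_{12}$ on $\cD_{12}$. This kernel is stable under convolution, and by (H4) it is an $\cH$-sub-bimodule. It is left orthogonal to $\cO_{12}$ and right orthogonal to $\cO_{21}$. So both functors
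\[
\cO_{12}\to\cD_{12}/\cN_{12}\leftarrow\cO_{21}
\]
are fully faithful.

Let $l\in\sL\subset\cB_1$ and $r\in\sR\subset\cB_2$. By (H4), $\Res_{21}(l*r)\cong r\boxtimes l\{\langle l,r\rangle\}$, and the unit $r\boxtimes l\to\Res_{21}(r*l)$ is an isomorphism. So the counit $r*l\{\langle l,r\rangle\}\to l*r$ has its cone in $\cN_{12}$. By Lemma \ref{lem:decomp}(a), the objects $l*r$ generate the bimodule $\cO_{12}$, and the objects $r*l$ generate $\cO_{21}$. Hence the two functors have the same image. We define $\sigma$ to be the resulting equivalence $\cO_{12}\to\cO_{21}$. It satisfies (\ref{eq:sigma}).

For three strands, let $\cD_{123}$ be generated by the six categories $\cO$, and let $\cN_{123}$ be the kernel of $\Res'_{123}$ on it. As above, $\cO_{123}$ embeds in $\cD_{123}/\cN_{123}$. Let $s<t$ be two of the strands and let $u$ be the third. By (H4), $\cN_{st}*\cB_u$ and $\cB_u*\cN_{st}$ lie in $\cN_{123}$. So the functors from $\cD_{st}\otimes\cB_u$ and $\cB_u\otimes\cD_{st}$ to $\cD_{123}/\cN_{123}$ factor through the quotient by $\cN_{st}$. This means that $\sigma$, applied to adjacent strands $s<t$, commutes with the projections to $\cD_{123}/\cN_{123}$, compatibly with all actions. Both sides of the Yang--Baxter equation are composites $\cO_{123}\to\cO_{321}$ of three such steps. Their inverses therefore become isomorphic after the embedding of $\cO_{123}$, and so they are isomorphic.
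\end{proof}

\subsection{Oppositely oriented strands}

Let $\sP_n\subset\cB^\vee$ consist of the functors $up_n$ with $u\in\cK$. The next lemma is an analogue of Lemma \ref{lem:decomp}(c) for $\cB^\vee$, where no Mackey filtration is available.

\begin{Lemma}\label{lem:orth}
If $n\ne k$ then $\Hom(\cH\sP_n,\sP_k\cH)=0$.
\end{Lemma}

\begin{proof}
Let $a\in\cA$, $u\in\cK$ and $h\in\cH$. Let $\partial_h$ be the right adjoint of $h*-$ on $\Ind\cB$. It is lax $\cH$-linear, and it is $\cK$-linear because $\cK$ is rigid. The adjunctions $(h*-)\dashv\partial_h$ and $p_k\dashv i_k$ give
\[
\Hom(ap_n,up_kh)=\Lax\big(a\,p_n\partial_h(r_k*-),\ u1_k\boxtimes-\big).
\]
By (\ref{eq:reslh}), $\partial_h$ preserves the subcategory generated under colimits by $\sL_s*\cH$, for every $s$. So it preserves the kernel of $p_n$, and the unit gives $p_n\partial_h\cong p_n\partial_hi_np_n$. Put $G=a\,p_n\partial_hi_n$. For $t\in1_n\cK1_k\boxtimes\cH$ define
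\[
\Phi(t)=\Lax\big(G(t*-),\ u1_k\boxtimes-\big).
\]
We must show that $\Phi(t_0)=0$, where $t_0=p_n(r_k)$. If $k<n$ then $t_0=0$. If $k>n$ then $t_0\in\cK\boxtimes\cH_+$, and we may treat each component $\beta\ne0$ of $\cH$ separately.

Let $z_1,\dots,z_s$ be the Chern classes of the tautological bundles on the component $\beta$ of $\M_\emptyset$. They act on each $\theta_\bi$ as the elementary symmetric functions in the dots of each colour. Let $\kappa$ be the tensor product of their cones on the constant sheaf. Take $t=u'\boxtimes\theta_\bi$. By Lemma \ref{lem:key}, the dot on the last strand of $\theta_\bi$ acts invertibly on $\Phi(t)$, and hence on $\Phi(t\otimes\kappa)$. It also acts nilpotently on $\Phi(t\otimes\kappa)$, because the $z_j$ do and a power of the dot lies in the ideal they generate. So $\Phi(t\otimes\kappa)=0$. These $t$ generate, so $\Phi(t_0\otimes\kappa)=0$.

Now $\Phi(t_0)$ is a Hom complex in $\cB^\vee$. By Propositions \ref{prop:dual} and \ref{prop:pure}, its weights are bounded below. We have shown that its Koszul complex for the operators $z_j$ vanishes, and these operators have positive weight. Hence $\Phi(t_0)=0$.
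\end{proof}

\begin{Proposition}\label{prop:mate}
The functors $m(\sigma^{-1})$ and $m(\sigma)$ are equivalences.
\end{Proposition}

\begin{proof}
We begin with the inverse braiding $\sigma':\cB_1\otimes\cB_2\to\cB_2\otimes\cB_1$, which satisfies $\sigma'(r\otimes l)\approx l\otimes r$. Its mate is
\[
m:\cX=\cB_2^\vee\otimes\cB_1\longrightarrow\cY=\cB_1\otimes\cB_2^\vee .
\]
Below, $\sR$ refers to $\cB_1$, while $\cK$, $\sL$, $l_n$ and $\sP_n$ refer to $\cB_2$. For $\varphi\in\sP_n$ and $r\in\sR$, the functor $m(\varphi\otimes r)$ kills $l_k$ for $k\ne n$, so it is determined by its value on $l_n$. This gives
\begin{equation}\label{eq:mate}
m(\varphi\otimes r)\approx r\otimes\varphi .
\end{equation}

\smallskip
\noindent{\bf Step 1.} Let $\cB^\vee_{\le n}\subset\cB_2^\vee$ be the sub-bimodule of functors that vanish on $\cB_2^{>n}$. By Proposition \ref{prop:dual} it is generated by $\cH\sP_{\le n}$, and evaluation at $l_n$ identifies $\cB^\vee_{\le n}/\cB^\vee_{<n}$ with $\cK1_n\boxtimes\cH$. By Lemma \ref{lem:decomp}(b), this evaluation sends $up_nh$ to $u\boxtimes h$ up to shift, naturally in $u$ and $h$. So the quotient is free on $\sP_n$ as a right $\cH$-module too, and $\cB^\vee_{\le n}$ is also generated by $\sP_{\le n}\cH$.

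This filtration induces filtrations $\cX_{\le n}$ and $\cY_{\le n}$ by full subcategories. Consider the subcategories generated by the following objects:
\begin{align*}
U_n&=\langle\cH\sP_n\otimes\sR\rangle, & W_n&=\langle\sP_n\otimes\sR\cH\rangle=\langle\sP_n\otimes\cB_1\rangle &&\text{in }\cX,\\
U'_n&=\langle\cH\sR\otimes\sP_n\rangle=\langle\cB_1\otimes\sP_n\rangle, & W'_n&=\langle\sR\otimes\sP_n\cH\rangle &&\text{in }\cY .
\end{align*}
Each of $U_{\le n}$ and $W_{\le n}$ generates $\cX_{\le n}$, and each of $U'_{\le n}$ and $W'_{\le n}$ generates $\cY_{\le n}$. By (\ref{eq:mate}), $m$ takes generators of $U_n$ and $W_n$ to generators of $U'_n$ and $W'_n$. It therefore suffices to show that $m$ is bijective on $\Hom(U_n,W_k)$ for all $n$ and $k$.

\smallskip
\noindent{\bf Step 2.} Suppose $n\neq k$. Let $\varphi\in\cH\sP_n$, $\varphi'\in\sP_k$, $r\in\sR_s$ and $b\in\cB_1$. Let $\bar q$ be the left $\cH$-linear right adjoint of $\cH\boxtimes\sR_s\to\cB_1$. Then
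\[
\Hom(\varphi\otimes r,\varphi'\otimes b)=\Hom_{\cB_2^\vee\boxtimes\sR_s}\big(\varphi\boxtimes r,\ \varphi'\cdot\bar q(b)\big),
\]
and this vanishes by Lemma \ref{lem:orth}. So $\Hom(U_n,W_k)=0$. The right $\cH$-linear left adjoint of $\sR_s\boxtimes\cH\to\cB_1$ gives $\Hom(U'_n,W'_k)=0$ in the same way.

In particular, $U_n$ is left orthogonal to $\cX_{<n}$ and $U'_n$ is left orthogonal to $\cY_{<n}$. So for $k=n$ both Hom complexes may be computed in the subquotients of the filtrations.

\smallskip
\noindent{\bf Step 3.} By Step 1, both $\cX_{\le n}/\cX_{<n}$ and $\cY_{\le n}/\cY_{<n}$ are $\cK1_n\boxtimes\cB_1$. The functor induced by $m$ is $u\boxtimes b\mapsto u\,T(b)$, where
\[
T(b)=(p_n\otimes1)\sigma'(b\otimes l_n)\in1_n\cK1_n\boxtimes\cB_1 .
\]
For the generators $b=r*h$ of $\cB_1$, Lemma \ref{lem:decomp}(b) gives $T(b)\approx1_n\boxtimes b$.

The equivalence $\sigma'$ maps $\cB_1\otimes\cB_2^{\ge n}$ onto $\cB_2^{\ge n}\otimes\cB_1$, since it matches their generators. Passing to subquotients, we find that $u\boxtimes b\mapsto T(b)u$ is an autoequivalence of $1_n\cK\boxtimes\cB_1$. So for generators $b,b'$ the map
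\[
\End(1_n)\otimes\Hom(b,b')\to\Hom(Tb,Tb')
\]
is an isomorphism on cohomology. The left and right actions of $\End(1_n)$ on $1_n\boxtimes b$ agree. Since $Tb\approx1_n\boxtimes b$ and $Tb'\approx1_n\boxtimes b'$, we obtain on cohomology
\[
\Hom(uTb,u'Tb')=\Hom(u,u')\otimes_{\End(1_n)}\Hom(Tb,Tb')=\Hom(u,u')\otimes\Hom(b,b').
\]
Thus the induced functor is fully faithful, and $m$ is an equivalence.

\smallskip
\noindent{\bf Step 4.} To treat $m(\sigma)$, pass to opposite categories. This commutes with tensor products, duals and mates. Verdier duality identifies $\cB^{\mathrm{op}}$ with a category of sheaves that is stable under induction and restriction. It changes induction only by shifts, and it exchanges $\sL$ with $\sR$. So Lemma \ref{lem:decomp}, formula (\ref{eq:reslh}) and Proposition \ref{prop:dual} hold for $\cB^{\mathrm{op}}$, with $q_n$ in the role of $p_n$. Lemma \ref{lem:key} holds for $\cH^{\mathrm{op}}$, since turning diagrams upside down is an anti-automorphism of the KLR algebra. By (\ref{eq:sigma}), $\sigma^{\mathrm{op}}$ has the property that we required of $\sigma'$. Hence Lemma \ref{lem:orth} and Steps 1--3 apply to it.
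\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Proposition \ref{prop:pure}. Part (2) is Lemma \ref{lem:closed} together with Proposition \ref{prop:dual}. Parts (3) and (4) are Propositions \ref{prop:braid} and \ref{prop:mate}.
\end{proof}

\end{document}
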